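\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n}}
\newcommand{\bn}{\bar{\nabla}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}

\title[Dual $k$-Minkowski flows without convexity]{Dual $k$-Minkowski flows without convexity:\\ curvature estimates and the sharp range of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

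\begin{document}

\begin{abstract}
Let $1\le k\le n$ and let $f$ be a positive smooth function on $\Sn$. We determine exactly when the flow
\[
\partial_tX=-f(\nu)\abs{X}^{\alpha}\sigma_k(\kappa)\nu
\]
converges, after normalization, from every star-shaped $k$-convex hypersurface. This happens if $\alpha>k+1$, if $\alpha=k+1$ and $k<n$, or if $\alpha=k+1=n+1$ and $f$ satisfies Aleksandrov's condition, and in no other case. The convergence is exponential in $C^\infty$ and the limit is strictly convex. For general $f$ and $k<n$, convergence was known for $\alpha>k+1$ and strictly convex initial data. The main step is a curvature estimate which assumes only $k$-convexity. It rests on a Liouville theorem for entire Lipschitz graphs with $\sigma_k=0$. Its stationary case is the global curvature estimate for $\sigma_k(\kappa)=g(X,\nu)$ for all $k$, including the range $3\le k<n/2$ left open by earlier work.
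\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The dual curvature measures of Huang, Lutwak, Yang and Zhang \cite{HLYZ16} have intermediate versions $C_{k,q}$, considered by Li, Sheng and Wang \cite{LSW20}. Let $K\subset\R^{n+1}$ be a smooth strictly convex body with the origin in its interior. Write $\nu$ for the outer normal, $\kappa$ for the principal curvatures, $r=\abs X$ and $u=\ip X\nu$. With respect to the normal variable $x\in\Sn$,
\begin{equation}\label{eq:density}
\frac{dC_{k,q}(K,\cdot)}{dx}=\frac1{n+1}\,\frac{u\,r^{q-n-1}}{\sigma_k(\kappa)} .
\end{equation}
The $q$-dual Christoffel--Minkowski problem asks for a body with a given density. For $\alpha=n+1-q$ its solutions are the self-similar solutions of
\begin{equation}\label{eq:flow}
\partial_tX=-f(\nu)r^\alpha\sigma_k(\kappa)\nu,\qquad 0<f\in C^\infty(\Sn).
\end{equation}
A dilation and a change of time turn \eqref{eq:flow} into the normalized flow
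\begin{equation}\label{eq:normflow}
\partial_tX=-f(\nu)r^\alpha\sigma_k(\kappa)\nu+\beta X ,
\end{equation}
whose stationary equation is
\begin{equation}\label{eq:stationary}
f(\nu)r^\alpha\sigma_k(\kappa)=\beta u .
\end{equation}
We call a smooth closed hypersurface \emph{admissible} if it is a smooth radial graph over $\Sn$ and is $k$-convex, that is, $\kappa\in\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. On this class \eqref{eq:flow} is a scalar parabolic equation.

We first review what is known. For $k=n$, admissible means strictly convex. In this case Li, Sheng and Wang \cite{LSW20a} proved convergence for $\alpha>n+1$, and for $\alpha=n+1$ under Aleksandrov's condition
\begin{equation}\label{eq:aleks}
\frac{\int_\Omega f}{\int_{\Sn}f}<1-\frac{\abs{\Omega^*}}{\abs{\Sn}},\qquad
\Omega^*=\{\xi\in\Sn:\ip\xi x\le0\ \text{for all }x\in\Omega\}.
\end{equation}
Here $\Omega$ ranges over the nonempty closed spherically convex sets contained in a closed hemisphere. For $k<n$ and $f\equiv1$, convergence for $\alpha\ge k+1$ was proved in \cite{LSW20} for convex initial data, and for all admissible data when $k=1$. Li, Xu and Zhang \cite{LXZ22} extended this to admissible data for $k\ge2$. For general $f$ and $\alpha>k+1$, Bryan, Ivaki and Scheuer \cite{BIS21} constructed a strictly convex solution of \eqref{eq:stationary}. H.~Sheng, W.~Sheng and Yang \cite{SSY26} then proved that, in the same range, \eqref{eq:normflow} converges exponentially from every strictly convex hypersurface enclosing the origin.

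We remove the convexity assumption from the theorem of \cite{SSY26} and reach the critical exponent.

\begin{theorem}\label{thm:main}
Let $1\le k\le n$ and let $f\in C^\infty(\Sn)$ be positive. Assume one of the following:
\begin{enumerate}
\item[(a)] $\alpha>k+1$;
\item[(b)] $\alpha=k+1$ and $k<n$;
\item[(c)] $\alpha=k+1$, $k=n$, and $f$ satisfies \eqref{eq:aleks}.
\end{enumerate}
In case {\rm(a)}, equation \eqref{eq:stationary} has exactly one admissible solution for each $\beta>0$. In cases {\rm(b)} and {\rm(c)}, it has an admissible solution for exactly one $\beta>0$, and the solution is unique up to dilation. All these solutions are strictly convex.

For such $\beta$ and every admissible $M_0$, the flow \eqref{eq:normflow} has a unique smooth admissible solution $M_t$ for all $t\ge0$. Its radial function converges to that of a solution of \eqref{eq:stationary}, and for some $\omega>0$
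\begin{equation}\label{eq:rate}
\norm{r(\cdot,t)-r_\infty}_{C^j(\Sn)}\le C_je^{-\omega t}\qquad(j\ge0,\ t\ge0).
\end{equation}
In case {\rm(a)} one can take $\omega=\beta(\alpha-k-1)$. The hypersurfaces $M_t$ become strictly convex in finite time and then remain so.
\end{theorem}

Case (c) is included to complete the list; existence and smooth convergence in that case are due to \cite{LSW20a}. The list cannot be enlarged, for any $f$.

\begin{theorem}\label{thm:sharp}
Let $1\le k\le n$ and let $f\in C^\infty(\Sn)$ be positive.
\begin{enumerate}
\item[(i)] If $\alpha<k+1$, there is a strictly convex admissible $M_0$ such that the maximal admissible solution of \eqref{eq:flow} exists only for a finite time and encloses a fixed ball throughout. In particular it does not contract to the origin.
\item[(ii)] If $\alpha=k+1=n+1$ and \eqref{eq:aleks} fails, then \eqref{eq:stationary} has no admissible solution for any $\beta$.
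\end{enumerate}
\end{theorem}

Part (i) adapts the counterexamples of \cite{LSW20a,LSW20}, and part (ii) is classical. We do not study special classes of subcritical data, such as origin-symmetric ones. Case (b) of Theorem \ref{thm:main} shows that Aleksandrov's obstruction has no counterpart for $k<n$.

\begin{corollary}\label{cor:main}
Let $1\le k<n$ and let $\phi\in C^\infty(\Sn)$ be positive. There is exactly one $c>0$ such that $c\phi$ is the density of $C_{k,n-k}(K,\cdot)$ for a smooth strictly convex body $K$ with the origin in its interior. The body is unique up to dilation.
\end{corollary}

The main difficulty is the curvature estimate. Without convexity there are no Gauss-map coordinates, and two derivatives of $f(\nu)$ produce a term quadratic in the curvature. The same term occurs for the equation
\begin{equation}\label{eq:elliptic}
\sigma_k(\kappa)=g(X,\nu).
\end{equation}
Guan, Li and Li \cite[Remark 3.5]{GLL12} asked whether a $C^1$ bound implies a curvature bound for admissible solutions of \eqref{eq:elliptic}. Guan, Ren and Wang \cite{GRW15} proved this for $k=2$ and for convex solutions, and Ren and Wang \cite{RW19,RW23} for $k=n-1$ and $k=n-2$. Recently Yan \cite{Yan26} proved it for $k\ge n/2$; see also Yang \cite{Yang26} for $k>n/2$. To our knowledge the range $3\le k<n/2$ has remained open. The stationary case of our parabolic estimate answers the question for every $k$.

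\begin{theorem}\label{thm:elliptic}
Let $2\le k\le n$ and let $M$ be an admissible solution of \eqref{eq:elliptic}, where $g>0$ is of class $C^2$ near $\{(X,\nu(X)):X\in M\}$. Then $\max_M\abs\kappa\le C$, where $C$ depends only on $n$, $k$, $\min u$, $\max r$, $\inf g$ and $\norm g_{C^2}$.
\end{theorem}

Our proof does not require a concavity inequality on all of $\Gamma_k$. We show instead that at a large maximum of the test function the negative principal curvatures are small compared with the mean curvature. To do so we blow up and prove that an entire Lipschitz graph with $\kappa\in\partial\Gamma_k$ is a convex cylinder (Theorem \ref{thm:liouville}). The Aleksandrov--Bakelman--Pucci argument carries this information back to the maximum point. There an elementary inequality (Lemma \ref{lem:concavity}) completes the estimate.

Several ingredients have precedents. Combining a blow-up with a Liouville theorem goes back, for gradient estimates for Hessian equations, to Dinew and Ko{\l}odziej \cite{DK17}; see \cite{FMW26} for Liouville theorems for bounded solutions. Our two-point argument is in the spirit of Ishii and Lions \cite{IL90}. Inequalities like Lemma \ref{lem:concavity} are known for $k=2$ under dynamic semiconvexity \cite{SY25}, and for general $k$ under semiconvexity \cite{Zh25}. Our proof of it uses the recursion of Huisken and Sinestrari \cite{HS99}. For test functions combining the curvature with the speed, compare \cite{LXZ22}. The residual estimate in Lemma \ref{lem:speed} and the convexity estimate in Lemma \ref{lem:convex} come from \cite{SSY26}, and we include short proofs.

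Section \ref{sec:prelim} collects the basic equations, and Section \ref{sec:c0c1} gives the speed, $C^0$ and $C^1$ bounds. The Liouville theorem is proved in Section \ref{sec:liouville} and the curvature estimate in Section \ref{sec:curv}. Sections \ref{sec:reg}--\ref{sec:unique} complete the proof of Theorem \ref{thm:main}. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\section{Geometric preliminaries and scalar equations}\label{sec:prelim}

\subsection{Elementary symmetric functions}
We write $(\lambda|i)$ for $\lambda$ with its $i$-th entry deleted, and
\[
F=\sigma_k(\lambda),\qquad F_i=\sigma_{k-1}(\lambda|i),\qquad F_{ip}=\sigma_{k-2}(\lambda|ip)\quad(p\ne i).
\]
A symmetric matrix is said to lie in $\Gamma_k$ if its eigenvalues do. We use the following standard facts \cite{CNS85,HS99}. The cone $\Gamma_k$ is convex, both for vectors and for matrices, and $\overline\Gamma_k+\Gamma_n\subset\Gamma_k$. On $\Gamma_k$ the function $F^{1/k}$ is concave, Maclaurin's inequalities hold, and $(\lambda|i)\in\Gamma_{k-1}$. The quotient $\sigma_j/\sigma_{j-1}$ is concave on $\Gamma_{j-1}$, where $\Gamma_0$ is the whole space. Finally,
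\begin{equation}\label{eq:identities}
\sum_iF_i=(n-k+1)\sigma_{k-1},\qquad \sum_iF_i\lambda_i^2=\sigma_1\sigma_k-(k+1)\sigma_{k+1}.
\end{equation}
For $k\ge2$ and $\lambda\in\Gamma_k$, the second identity applied to $\sigma_{k-1}(\lambda|i)$ gives
\begin{equation}\label{eq:recursion}
\sigma_1(\lambda)-\frac F{F_i}=\frac{k-1}k\sum_{p\ne i}\lambda_p+\frac1k\sum_{p\ne i}\frac{F_{ip}}{F_i}\lambda_p^2 .
\end{equation}

\begin{lemma}\label{lem:cone}
Let $k\ge2$ and $\lambda\in\overline\Gamma_k$. Then $\sigma_1(\lambda)F_i\ge F$ for all $i$. If $\lambda$ has a negative entry, then $F_i>0$ for all $i$.
\end{lemma}

\begin{proof}
The right side of \eqref{eq:recursion} is nonnegative on $\Gamma_k$, which gives the first assertion. For the second we may assume $k<n$. If $F_i=0$, then $F=0$, so $\sigma_{k-1}(\lambda|i)=\sigma_k(\lambda|i)=0$. Thus the derivative of order $n-1-k$ of $\prod_{p\ne i}(t+\lambda_p)$ has a multiple root at $0$. By Rolle's theorem this real-rooted polynomial vanishes at $0$ to order at least $n-k+1$. Hence $\lambda$ has at most $k-1$ nonzero entries. Then $\sigma_j(\lambda)\ge0$ for every $j$, so $\prod_p(t+\lambda_p)$ has no positive root and all $\lambda_p\ge0$.
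\end{proof}

\subsection{Radial coordinates and normalization}
Let $\bn$ be the connection of $\Sn$, and put
\[
m=\alpha-k-1,\qquad S=f(\nu)r^\alpha\sigma_k(\kappa),\qquad P=S/u .
\]
For a radial graph $X=e^{\vartheta(\xi)}\xi$ set $\varrho=(1+\abs{\bn\vartheta}^2)^{1/2}$ and $\gamma=(I+\bn\vartheta\otimes\bn\vartheta)^{-1/2}$. Then $u=r/\varrho$ and $\nu=(\xi-\bn\vartheta)/\varrho$. The principal curvatures are the eigenvalues of $(r\varrho)^{-1}(I-\gamma\bn^2\vartheta\,\gamma)$. Hence \eqref{eq:normflow} reads
\begin{equation}\label{eq:scalar}
\vartheta_t=\beta-P,\qquad P=e^{m\vartheta}f(\nu)\varrho^{1-k}\sigma_k(I-\gamma\bn^2\vartheta\,\gamma).
\end{equation}
This is parabolic at admissible functions, so there is a unique short-time solution. Differentiating $P$ in time gives
\begin{equation}\label{eq:P}
P_t=\bar a^{ij}\bn_i\bn_jP+\bar b^i\bn_iP+mP(\beta-P),
\end{equation}
where $\bar a^{ij}=-\partial P/\partial\vartheta_{ij}$ is positive definite and $\bar b^i=-\partial P/\partial\vartheta_i$.

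If $X$ solves \eqref{eq:normflow}, then $e^{-\beta t}X$ solves \eqref{eq:flow} in the time $\int_0^te^{m\beta s}ds$. If $m=0$, then $P$ is invariant under dilations and we may let $\beta$ depend on $t$. The corresponding solutions differ from that of \eqref{eq:flow} only by the factor $\exp\int_0^t\beta$.

\subsection{Evolution equations}
We consider the more general flow
\begin{equation}\label{eq:general}
\partial_tX=-S\nu+\beta(t)X,\qquad S=\psi(X,\nu)\sigma_k(\kappa),\qquad \ell=\log\psi .
\end{equation}
Let $h$ be the second fundamental form, $H=\sigma_1(\kappa)$, and $\nabla$ the induced connection. Define
\[
a^{ij}=\psi\frac{\partial\sigma_k}{\partial h_{ij}},\qquad G=a^{ij}(h^2)_{ij},\qquad
\cL=\partial_t-a^{ij}\nabla_i\nabla_j-S\ip{D_\nu\ell}{\nabla\,\cdot\,},
\]
and $\abs{\nabla w}_a^2=a^{ij}w_iw_j$. Here $D_\nu\ell\in\nu^\perp$ is the spherical gradient. We compute in an orthonormal frame which diagonalizes $h$ at the given point, and $X^\top$ denotes the tangential part of $X$.

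\begin{lemma}\label{lem:evolution}
Along \eqref{eq:general},
\begin{align}
\cL S&=GS-k\beta S+S\ip{D_X\ell}{\beta X-S\nu},\label{eq:LS}\\
\cL u&=Gu-(k+1)S+\beta u+S\ip{D_X\ell}{X^\top},\label{eq:Lu}\\
\cL(r^2/2)&=(k-1)Su+\beta r^2-\textstyle\sum_ia^{ii}-S\ip{D_\nu\ell}{X},\label{eq:Lr}\\
(\cL h)_{ii}&\le G\kappa_i-SQ_i+S_i^2/S+C(1+\abs h^2).\label{eq:Lh}
\end{align}
Here $Q_i=-D^2\log\sigma_k(h)[\nabla_ih,\nabla_ih]\ge0$, and $C$ depends only on $n$, $k$ and bounds for $S$, $\beta$, $D\ell$ and $D^2\ell$.
\end{lemma}

\begin{proof}
We have $\partial_t\nu=\nabla S$ and $\partial_th^i_j=\nabla^i\nabla_jS+S(h^2)^i_j-\beta h^i_j$, which give \eqref{eq:LS}. Equations \eqref{eq:Lu} and \eqref{eq:Lr} follow from $\partial_tu=-S+\beta u+\ip X{\nabla S}$ and
\[
\nabla u=h(X^\top),\qquad \nabla^2u=\nabla_{X^\top}h+h-uh^2,\qquad \nabla^2(r^2/2)=I-uh .
\]
For \eqref{eq:Lh}, differentiate $\log S$ twice:
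\[
S_{ii}=S_i^2/S+S\nabla_i\nabla_i\ell+a^{pq}\nabla_i\nabla_ih_{pq}-SQ_i .
\]
By the Codazzi equations, $\nabla_i\nabla_i\ell=\ip{D_\nu\ell}{\nabla h_{ii}}+O(1+\kappa_i^2)$. By Simons' identity, $a^{pq}\nabla_i\nabla_ih_{pq}=a^{pq}\nabla_p\nabla_qh_{ii}+G\kappa_i-kS\kappa_i^2$.
\end{proof}

\section{Uniform bounds for the radial and support functions}\label{sec:c0c1}

In this section and in Sections \ref{sec:reg} and \ref{sec:conv}, one of (a)--(c) is assumed and $M_t$, $0\le t<T$, is the maximal admissible solution of \eqref{eq:normflow}. If $m>0$, then $\beta>0$ is constant. If $m=0$, the correct constant is not yet known, and we take
\begin{equation}\label{eq:beta}
\beta(t)=\frac1{\abs{\Sn}}\int_{\Sn}P(\xi,t)\,d\xi ,
\end{equation}
so that $\int_{\Sn}\vartheta\,d\xi$ is constant. Constants may depend on $M_0$ and the data, but not on $t$.

\begin{lemma}\label{lem:speed}
We have $C^{-1}\le P\le C$. If $m>0$, then $\abs{P-\beta}\le Ce^{-m\beta t}$ and $\abs\vartheta\le C$. If $m=0$, then $\min P$ is nondecreasing and $\max P$ is nonincreasing.
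\end{lemma}

\begin{proof}
By \eqref{eq:P} and the maximum principle, $P$ lies between the solutions of $y'=my(\beta-y)$ with initial values $\min P(\cdot,0)$ and $\max P(\cdot,0)$. These are constant if $m=0$, and the comparison can be started at any time. If $m>0$ they equal $\beta/(1+ce^{-m\beta t})$ with $c>-1$. The bound for $\vartheta$ follows by integrating $\vartheta_t=\beta-P$.
\end{proof}

\begin{proposition}\label{prop:c1}
We have $C^{-1}\le u\le r\le C$ and $C^{-1}\le S\le C$.
\end{proposition}

\begin{proof}
Assume first (a) or (b). Suppose that the minimum of $w=u/r$ over a time interval $[0,T']$ is attained at a positive time and is less than $1$. At that point $X^\top\ne0$ and $\nabla\log u=\nabla\log r=X^\top/r^2$. So $X^\top$ is a principal direction, say $e_1$, with curvature $\kappa_1=u/r^2>0$. Since $D_X\ell=\alpha X/r^2$, equations \eqref{eq:Lu} and \eqref{eq:Lr} give
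\[
0\ge\cL\log w=G+mP-(\alpha+k-1)\frac{Su}{r^2}+\frac{S\ip{\bn\log f}{X}}{r^2}+\frac{\sum_ia^{ii}}{r^2}-\frac{a^{11}\abs{X^\top}^2}{r^4}.
\]
As $\kappa_1>0$, we have $F_1\le\sigma_{k-1}$. Hence $\sum_{i>1}F_i\ge(n-k)\sigma_{k-1}$ by \eqref{eq:identities}. Multiplying by $r/S$, we obtain
\begin{equation}\label{eq:gradient}
\frac mw+(n-k)\frac{\sigma_{k-1}}{r\sigma_k}\le\alpha+k-1+\max\abs{\bn\log f}.
\end{equation}
In case (a) the first term bounds $w$ from below. In case (b) we have $r^k\sigma_k=Pw/f\le Cw$, and Maclaurin's inequality gives
\[
\frac{\sigma_{k-1}}{r\sigma_k}\ge c\,(r^k\sigma_k)^{-1/k}\ge c\,w^{-1/k}.
\]
So $w$ is again bounded from below. Thus $\abs{\bn\vartheta}\le C$ in both cases, and $\abs\vartheta\le C$ by Lemma \ref{lem:speed} or by \eqref{eq:beta}.

In case (c) we use the solution of Aleksandrov's problem in the smooth category \cite{LSW20a}: under \eqref{eq:aleks}, equation \eqref{eq:stationary} has a smooth strictly convex solution $\vartheta_*$ for some constant $\beta_*$. By \eqref{eq:scalar}, $P\ge\beta_*$ at a spatial maximum of $\vartheta-\vartheta_*$, and $P\le\beta_*$ at a minimum. So $\osc(\vartheta-\vartheta_*)$ is nonincreasing, and $\abs\vartheta\le C$. Since $M_t$ is convex, $u\ge\min r$.

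In all cases the bounds for $S=Pu$ follow from Lemma \ref{lem:speed}.
\end{proof}

\section{A Liouville theorem for the degenerate equation}\label{sec:liouville}

For a function $v$ on a domain in $\R^n$, let $\kappa[v]$ be the principal curvatures of its graph, taken with the downward normal as outer normal. They are the eigenvalues of the Jacobian matrix of $Dv/\sqrt{1+\abs{Dv}^2}$.

\begin{theorem}\label{thm:liouville}
Let $1\le k\le n$ and let $v\in C^{1,1}_{\rm loc}(\R^n)$ satisfy $\abs{Dv}\le L$ and $\kappa[v]\in\partial\Gamma_k$ almost everywhere. Then, after a rotation of $\R^n$, $v$ is the sum of an affine function and a convex function of $k-1$ variables.
\end{theorem}

For $k=1$ this is Moser's theorem on Lipschitz minimal graphs \cite{Mos61}. We shall use the Bony--Jensen principle (see \cite[Lemma A.3]{CIL92}): if a $C^{1,1}$ function $w$ has a local minimum at $x_0$, then any set of full measure contains points $x_j\to x_0$ of twice differentiability with $D^2w(x_j)\ge-o(1)I$.

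\begin{lemma}\label{lem:matrix}
Let $A\in\overline\Gamma_k$ be a quadratic form on $\R^n$, and let $e$ be a unit vector with $A(e)\le-b<0$. Then the quadratic form $B(\eta)=\max_{s\in\R}A(\eta+se)$ satisfies $B-\frac bnI\in\overline\Gamma_k$.
\end{lemma}

\begin{proof}
We have $B\ge A$, and $e$ lies in the kernel of $B$. Diagonalize $B$ in an orthonormal basis with $e_n=e$. The diagonal part of $A$ is an average of conjugates of $A$ by diagonal sign matrices, so it lies in $\overline\Gamma_k$. Therefore $\lambda=(B_{11},\dots,B_{n-1,n-1},-b)\in\overline\Gamma_k$. For $0<\eps<b/n$ consider the path
\[
\lambda(s)=\lambda+se_n+(\eps-s/n)(1,\dots,1),\qquad 0\le s\le b .
\]
It starts in $\Gamma_k$ and its last entry is negative. While it stays in $\Gamma_k$ we thus have $F_n\ge\sigma_{k-1}$, and
\[
\frac d{ds}\sigma_k(\lambda(s))=F_n-\frac{n-k+1}n\sigma_{k-1}\ge0 .
\]
So the path never leaves $\Gamma_k$. Take $s=b$ and let $\eps\to0$.
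\end{proof}

The next lemma is a Hopf lemma for the distance between the graph and its translates. The point is that its constant does not depend on the scale $R$ or on the slope $\mu$.

\begin{lemma}\label{lem:hopf}
Let $v$ be as in Theorem \ref{thm:liouville}, let $M$ be its graph, and let $d$ be the distance to $M$. Let $e\in\R^n$ be a unit vector, $\mu>\sup\partial_ev$, and $E=(e,\mu)/\sqrt{1+\mu^2}$. For each $\delta\in(0,1]$ there is $c=c(n,L,\delta)>0$ such that, for $Y_0\in M$ and $R>0$,
\[
d(Y_0+RE)\ge\delta R\quad\Longrightarrow\quad d(Y_0+tE)\ge ct\quad\text{for }0<t<R .
\]
\end{lemma}

\begin{proof}
After a translation and a dilation, $Y_0=0$ and $R=1$. By the choice of $\mu$, the point $Y+tE$ lies strictly above $M$ for all $Y\in M$ and $t>0$.

\medskip\noindent\emph{Step 1: the barrier.}
Put $\rho=\delta/2$ and fix $N\ge4$ with $\sqrt{2N}\ge8n/\rho^2$. For $\tau\in(0,1)$ and $\eps>0$ define, on $\{(Y,t)\in\R^{n+1}\times(0,1]:z<t\}$,
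\[
z=\tau+\frac{\abs Y^2}{\rho^2},\qquad \varphi=\frac{(t-z)^2}t,\qquad \Psi=\eps\big(\exp(N\varphi)-1\big).
\]
Write $\chi=z/t\in(0,1)$ and $\Psi'=\eps N\exp(N\varphi)$. Then $\varphi=t(1-\chi)^2$, $\varphi_t=1-\chi^2$, $\varphi_{tt}=2\chi^2/t$ and $\varphi_z=-2(1-\chi)$. Hence
\begin{equation}\label{eq:b}
b:=\Psi_{tt}\ge\Psi'\big(N(1-\chi)^2+2\chi^2\big)\ge\Psi'\Big(\frac N2(1-\chi)^2+1\Big).
\end{equation}
In particular $b\ge\eps$ and $b\ge\sqrt{2N}\,\Psi'(1-\chi)$. As a function of $(z,t)$, $\Psi$ is convex. Therefore its Hessian in $(Y,t)$ satisfies
\begin{equation}\label{eq:hessPsi}
D^2\Psi(\xi,s)\ge-\frac{4\Psi'(1-\chi)}{\rho^2}\abs\xi^2\ge-\frac b{2n}\abs\xi^2
\qquad(\xi\in\R^{n+1},\ s\in\R).
\end{equation}
Since $\abs Y^2\le\rho^2t$ and $\Psi\ge\eps N\varphi$, we also have
\begin{equation}\label{eq:gradPsi}
\abs{D_Y\Psi}^2\le16\rho^{-2}(\Psi')^2\varphi\le C\eps\Psi,\qquad \Psi\le C\eps ,
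\end{equation}
with $C=C(n,\delta)$.

Let $\eps$ be the largest number such that $d(Y+tE)\ge\Psi(Y,t)$ on the set $\mathcal D=\{Y\in M,\ z<t\le1\}$. The left side is positive on the compact set $\overline{\mathcal D}$, and $\varphi=0$ on $\overline{\mathcal D}\setminus\mathcal D$. So $\eps>0$, and equality holds at some $(Y,t)\in\mathcal D$. We claim that $\eps\ge\eps_0(n,L,\delta)>0$. Given this, we have $d(tE)\ge\eps_0(t-\tau)^2/t$ for $t>\tau$, and the lemma follows as $\tau\to0$.

If $t=1$, then $\abs Y<\delta/2$ and $d(Y+E)\ge\delta/2$, so $\eps\ge\frac12\delta\exp(-N)$. From now on suppose that $t<1$ and that $\eps$ is small.

\medskip\noindent\emph{Step 2: the first and second variations.}
Let $X\in M$ be a point nearest to $Y+tE$, and write $d=\Psi>0$ for the distance. Then $Y+tE-X=-d\nu_X$. The function
\[
(X',Y',t')\longmapsto\abs{Y'+t'E-X'}-\Psi(Y',t')
\]
on $M\times M\times\R$ has a local minimum at $(X,Y,t)$, and it is $C^{1,1}$ near this point. The first variation in $Y'$ gives
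\[
\nu_X+D_Y\Psi=\sigma\nu_Y\qquad\text{for some }\sigma\in\R .
\]
Both normals have last component at most $-(1+L^2)^{-1/2}$, and $\abs{D_Y\Psi}\le C\eps$. So for small $\eps$ we have $\sigma>0$, and the angle $\phi$ between the normals is acute, with $\sin\phi\le\abs{D_Y\Psi}$.

Let $\pi$ be the orthogonal projection onto $T_XM$. If $M$ is $C^2$, with second fundamental forms $A_X$ and $A_Y$, the second variation in the direction $(\zeta,\xi,s)\in T_XM\times T_YM\times\R$ gives
\begin{equation}\label{eq:second}
\sigma A_Y(\xi)\ge A_X(\zeta)-\frac1d\abs{\pi\xi+s\pi E-\zeta}^2+D^2\Psi(\xi,s).
\end{equation}
In general, apply the Bony--Jensen principle in graph coordinates and pass to limits of the bounded Hessians of $v$ at the two base points. This gives \eqref{eq:second} for some forms $A_X,A_Y\in\partial\Gamma_k$.

\medskip\noindent\emph{Step 3: the contradiction.}
Taking $(\zeta,\xi,s)=(\pi E,0,1)$ gives $A_X(\pi E)\le-b$. Since $\abs{\pi E}\le1$, Lemma \ref{lem:matrix} applies to $A_X$ and the direction of $\pi E$. Let $B$ be the resulting form. Let $O$ be the rotation by the angle $\phi$ in the plane of the two normals which maps $T_XM$ onto $T_YM$. For $\eta\in T_XM$,
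\[
\abs{\pi O\eta-\eta}\le(1-\cos\phi)\abs\eta\le\abs{D_Y\Psi}^2\abs\eta .
\]
Take $\xi=O\eta$ and $\zeta=\eta+s\pi E$ in \eqref{eq:second}, use \eqref{eq:hessPsi}, and maximize over $s$. We get
\[
\sigma A_Y(O\eta)\ge B(\eta)-\Big(\frac b{2n}+\frac{\abs{D_Y\Psi}^4}{\Psi}\Big)\abs\eta^2 .
\]
By \eqref{eq:gradPsi}, $\abs{D_Y\Psi}^4/\Psi\le C\eps^3$. For small $\eps$ this is less than $\eps/(2n)\le b/(2n)$. Then $\sigma A_Y\circ O>B-\frac bnI$, so $A_Y\in\Gamma_k$. This contradicts $A_Y\in\partial\Gamma_k$ and proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
We may assume $v(0)=0$. We first show that, for every unit vector $e$,
\begin{equation}\label{eq:blowdown}
\lim_{R\to\infty}v(Re)/R=\mu_e:=\sup\partial_ev .
\end{equation}
Clearly $v(Re)\le\mu_eR$. If \eqref{eq:blowdown} fails, there is $\delta_0>0$ such that for each $y\in\R^n$ some $R>0$ satisfies $v(y+Re)-v(y)\le(\mu_e-\delta_0)R$. The distance to the graph lies between $(1+L^2)^{-1/2}$ times the height above the graph and that height. So Lemma \ref{lem:hopf} applies at $Y_0=(y,v(y))$ for every $\mu\in(\mu_e,\mu_e+1)$, with $\delta$ depending only on $\delta_0$ and $L$. Letting $t\to0$ in its conclusion gives $\mu-\partial_ev(y)\ge c$, with $c>0$ independent of $y$ and $\mu$. This contradicts the definition of $\mu_e$.

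Let $\mathcal K$ be the closed convex hull of $Dv(\R^n)$. By \eqref{eq:blowdown}, the functions $v_R(x)=v(Rx)/R$ converge locally uniformly to the support function $v_\infty$ of $\mathcal K$. Suppose that $\dim\mathcal K\ge k$. In suitable coordinates $x=(x',x'')\in\R^k\times\R^{n-k}$ we then have $v_\infty(x)\ge\ip{p_0}x+2c\abs{x'}$ for some $p_0$ and $c>0$. Put
\[
w(x)=\ip{p_0}x+c\abs{x'}^2-\eps\abs{x''}^2 .
\]
On $B_1$ the gradient of $w$ is bounded independently of $\eps\in(0,1)$. By the minimax principle, $k$ principal curvatures of its graph are bounded below by a positive constant and the others by $-C\eps$. Fix $\eps$ so small that $\kappa[w]\in\Gamma_k$ on $B_1$. Now $v_\infty-w$ is positive on $\partial B_1$ and vanishes at $0$. So $v_R-w$ has an interior minimum for large $R$. By the Bony--Jensen principle this contradicts $\kappa[v_R]\in\partial\Gamma_k$ almost everywhere.

Thus $\dim\mathcal K\le k-1$, and $v$ is an affine function plus a function of $k-1$ variables. At almost every point at most $k-1$ principal curvatures are nonzero. As at the end of the proof of Lemma \ref{lem:cone}, they are then nonnegative. Hence $v$ is convex.
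\end{proof}

\begin{corollary}\label{cor:measure}
Let $2\le k\le n$ and $R_j\to\infty$. Let $v_j\in C^\infty(B_{R_j})$ satisfy $\abs{Dv_j}+\abs{D^2v_j}\le L$, $\kappa[v_j]\in\Gamma_k$ and $\sup\sigma_k(\kappa[v_j])\to0$. Then for every $\eps>0$,
\[
\big|\{x\in B_1:\min_i\kappa_i[v_j](x)<-\eps\}\big|\to0 .
\]
\end{corollary}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. So assume that $v_j-v_j(0)\to v$ in $C^1_{\rm loc}$, where $v\in C^{1,1}(\R^n)$. Let $v$ be twice differentiable at $x$, and let $\eta>0$. Perturbing the Taylor polynomial at $x$, we find $x_j^\pm\to x$ with
\[
D^2v_j(x_j^+)\le D^2v(x)+\eta I,\qquad D^2v_j(x_j^-)\ge D^2v(x)-\eta I .
\]
The first inequality shows that $\kappa[v](x)\in\overline\Gamma_k$, and the second that $\kappa[v](x)\notin\Gamma_k$. By Theorem \ref{thm:liouville}, $\sigma_{k+1}(\kappa[v])=0$ almost everywhere.

The function $\sigma_{k+1}(\kappa[v_j])$ is a sum of Jacobian minors of the map $Dv_j/\sqrt{1+\abs{Dv_j}^2}$. These maps are uniformly Lipschitz and converge locally uniformly, so their minors converge weakly. By \eqref{eq:identities},
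\[
\int_{B_1}\sum_iF_i\kappa_i^2\,dx=\int_{B_1}\big(\sigma_1\sigma_k-(k+1)\sigma_{k+1}\big)\,dx\to0 .
\]
The integrand is nonnegative. By Lemma \ref{lem:cone} and compactness, it has a uniform positive lower bound where $\min_i\kappa_i\le-\eps$.
\end{proof}

\section{Curvature estimates}\label{sec:curv}

Throughout this section $2\le k\le n$.

\subsection{A concavity inequality near the positive cone}
For $\lambda\in\Gamma_k$ and $\eta\in\R^n$ put $\cQ(\eta)=-D^2\log\sigma_k(\lambda)[\eta,\eta]\ge0$.

\begin{lemma}\label{lem:concavity}
For each $\eps>0$ there is $\delta=\delta(n,k,\eps)>0$ with the following property. Let $\lambda\in\Gamma_k$ and $H=\sigma_1(\lambda)$, and suppose that $\min_p\lambda_p\ge-\delta H$ and $F\le\delta H^k$. Then for every $i$ and every $\eta\in\R^n$,
\begin{equation}\label{eq:concavity}
F\cQ(\eta)+2\sum_{p\ne i}F_{ip}\eta_p^2\ge(1-\eps)\frac{F_i}H\Big(\sum_p\eta_p\Big)^2 .
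\end{equation}
\end{lemma}

\begin{proof}
Normalize $H=1$, so that $\abs\lambda\le1$. By compactness it suffices to consider a fixed $i$ and a sequence $\lambda\to\bar\lambda$, where $\bar\lambda$ has nonnegative entries and at most $k-1$ of them are nonzero. Let $F_i\mathcal E$ denote the left side of \eqref{eq:concavity}, and let a prime denote differentiation in the direction $\eta$. We shall show that $(H')^2\le D\mathcal E$, where $D$ is independent of $\eta$ and $\limsup D\le1$. All sums below are over $p\ne i$.

\medskip\noindent\emph{Case 1: $(\bar\lambda|i)$ has at most $k-2$ nonzero entries.}
Put
\[
y=\frac F{F_i},\qquad y_p=\frac{F_i}{F_{ip}}=\lambda_p+\frac{\sigma_{k-1}(\lambda|ip)}{\sigma_{k-2}(\lambda|ip)},\qquad \zeta_p=\eta_p-\lambda_p\frac{y_p'}{y_p}.
\]
The functions $y_p$ are positive and concave on $\Gamma_k$. Hence
\[
\Big(\frac{\lambda_p^2}{y_p}\Big)'=\frac{\lambda_p}{y_p}(\eta_p+\zeta_p),\qquad
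\Big(\frac{\lambda_p^2}{y_p}\Big)''=\frac{2\zeta_p^2}{y_p}-\frac{\lambda_p^2y_p''}{y_p^2}\ge\frac{2\zeta_p^2}{y_p}.
\]
Differentiating \eqref{eq:recursion} once and twice gives
\[
H'=y'+\sum\Big[\Big(\frac{k-1}k+\frac{\lambda_p}{ky_p}\Big)\eta_p+\frac{\lambda_p}{ky_p}\zeta_p\Big],\qquad
-y''\ge\frac2k\sum\frac{\zeta_p^2}{y_p}.
\]
Since $\log F_i$ is concave, $\cQ(\eta)\ge-(\log y)''$. Therefore
\[
\mathcal E\ge\frac{(y')^2}y+\sum\Big(\frac{2\eta_p^2}{y_p}+\frac{2\zeta_p^2}{ky_p}\Big).
\]
The Cauchy--Schwarz inequality gives $(H')^2\le D\mathcal E$ with
\begin{align*}
D&=y+\sum\Big[\frac{y_p}2\Big(\frac{k-1}k+\frac{\lambda_p}{ky_p}\Big)^2+\frac{\lambda_p^2}{2ky_p}\Big]\\
&=y+\frac{k+1}{2k}(H-y)+\frac{(k-1)^2}{2k^2}\sum(y_p-\lambda_p),
\end{align*}
where we used \eqref{eq:recursion} again. As $y\le H=1$, the first two terms add up to at most $1$. If $y_p-\lambda_p>0$, then $(\lambda|ip)\in\Gamma_{k-1}$, and Maclaurin's inequality gives $y_p-\lambda_p\le C\sigma_{k-1}(\lambda|ip)^{1/(k-1)}$. This tends to zero in the present case. So $\limsup D\le1$.

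\medskip\noindent\emph{Case 2: $(\bar\lambda|i)$ has exactly $k-1$ nonzero entries.}
Let $\Pi>0$ be their product. Then $\bar\lambda_i=0$, $F\to0$ and $F_i\to\Pi$. If $\bar\lambda_p>0$, then $F_p\to0$ and $F_{ip}\to\Pi/\bar\lambda_p$. If $\bar\lambda_p=0$, then $F_p\to\Pi$ and $F_{ip}\to\sigma_{k-2}(\bar\lambda)>0$. The concavity of $F^{1/k}$ gives $F\cQ(\eta)\ge(F')^2/(kF)$. Moreover,
\[
H'=\frac{F'}{F_i}+\sum\Big(1-\frac{F_p}{F_i}\Big)\eta_p .
\]
Thus $(H')^2\le D\mathcal E$ with
\[
D=\frac{kF}{F_i}+\sum\frac{F_i}{2F_{ip}}\Big(1-\frac{F_p}{F_i}\Big)^2\longrightarrow\frac12\sum\bar\lambda_p=\frac12 .\qedhere
\]
\end{proof}

\subsection{The curvature estimate for general data}
We consider admissible solutions of \eqref{eq:general} on $[0,T']$ along which
\begin{equation}\label{eq:hyp}
K^{-1}\le u\le r\le K,\quad K^{-1}\le S\le K,\quad \abs\beta\le K,\quad \abs\ell+\abs{D\ell}+\abs{D^2\ell}\le K .
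\end{equation}
Put $s_0=1/(2K)$ and $\theta_0=(1-\frac1{2K^2})^2$, and let $\theta=(1+\theta_0)/2\in(\theta_0,1)$.

\begin{proposition}\label{prop:c2}
There is $N=N(n,k,K)\ge1$ such that the weight
\[
\Theta=(S-s_0)^\theta u^N
\]
has the following property. Let $\tau>0$. If the maximum $\Lambda$ of $H/\Theta$ over $[0,T']$ is attained at a time $t_0\ge\tau$, then $\Lambda\le C(n,k,K,\tau)$.
\end{proposition}

\begin{proof}
Let $(X_0,t_0)$ be the maximum point. We have $\abs h\le H$, and $H\ge c$ by Maclaurin's inequality. Lemma \ref{lem:cone} gives
\begin{equation}\label{eq:aii}
a^{ii}\ge S/H,\qquad G\ge SH/n .
\end{equation}
Also $\abs{\nabla u}_a^2\le r^2G$.

\medskip\noindent\emph{Step 1: the estimate at an almost convex point.}
We choose $N$ and $\delta>0$, depending only on $n$, $k$ and $K$, such that $\Lambda\le C$ whenever
\begin{equation}\label{eq:almost}
\min_i\kappa_i\ge-\delta H,\qquad \sigma_k\le\delta H^k\qquad\text{at }(X_0,t_0).
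\end{equation}
Let $\eps>0$, and let $\delta$ be given by Lemma \ref{lem:concavity}. Put $\eta^{i}_p=\nabla_ih_{pp}$. The formula for the second derivatives of $\sigma_k$ at a diagonal matrix and the Codazzi equations give
\begin{align*}
F\sum_iQ_i&=\sum_i\Big(F\cQ(\eta^i)+\sum_{p\ne q}F_{pq}(\nabla_ih_{pq})^2\Big)\\
&\ge\sum_i\Big(F\cQ(\eta^i)+2\sum_{p\ne i}F_{ip}(\eta_p^i)^2\Big).
\end{align*}
Under \eqref{eq:almost} it follows that $S\sum_iQ_i\ge(1-\eps)\abs{\nabla H}_a^2/H$. Summing \eqref{eq:Lh} over $i$ and using \eqref{eq:aii}, we obtain
\[
\cL\log H\le C_1G+\eps\abs{\nabla\log H}_a^2+\frac{\abs{\nabla S}_a^2}{S^2},\qquad C_1=C_1(n,k,K).
\]
On the other hand, \eqref{eq:LS} and \eqref{eq:Lu} give
\[
\cL\log\Theta\ge NG+\theta\frac{\abs{\nabla S}_a^2}{(S-s_0)^2}-CN .
\]
We have $S^{-2}\le\theta_0(S-s_0)^{-2}$. At the maximum point,
\[
\abs{\nabla\log H}_a^2=\abs{\nabla\log\Theta}_a^2\le\frac{2\abs{\nabla S}_a^2}{(S-s_0)^2}+2N^2K^4G .
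\]
Choose $N=C_1+2$, and then $\eps$ with $2\eps\le\theta-\theta_0$ and $2\eps N^2K^4\le1$. Then
\[
0\le\cL\log(H/\Theta)\le-G+CN ,
\]
and \eqref{eq:aii} bounds $H$ and hence $\Lambda$. From now on $N$ and $\delta$ are fixed, so $C^{-1}\le\Theta\le C$.

\medskip\noindent\emph{Step 2: blow-up.}
Suppose that the proposition fails. Then there is a sequence of solutions, with the same $K$ and $\tau$, for which $\Lambda\to\infty$. We omit the index. Everywhere $\abs h\le C\Lambda$, and $H(X_0,t_0)\ge c\Lambda$. The second condition in \eqref{eq:almost} holds for large $\Lambda$, so by Step 1 the first one fails. Thus, for a fixed $\eps_1>0$,
\begin{equation}\label{eq:bad}
\min_i\kappa_i(X_0,t_0)\le-2\eps_1\Lambda .
\end{equation}
Below, constants may depend on $\eps_1$.

By \eqref{eq:hyp} the radial function is uniformly Lipschitz in space and time. Put $e=X_0/\abs{X_0}$. There is a fixed $\rho_0\in(0,\tau)$ such that, for $t_0-\rho_0\le t\le t_0$, a piece of $M_t$ is the graph
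\[
\{X_0+x-w(x,t)e:\ x\perp e,\ \abs x<\rho_0\},\qquad w(0,t_0)=0,\quad\abs{Dw}\le C .
\]
Set
\[
v(y,s)=\Lambda\,w(y/\Lambda,\ t_0+s\Lambda^{-k-1}),\qquad\abs y<\rho_0\Lambda,\quad-1\le s\le0 .
\]
Then $\abs{Dv}+\abs{D^2v}\le C$, $\kappa[v]=\kappa/\Lambda$ and $\sigma_k(\kappa[v])\le C\Lambda^{-k}$. Let
\[
\cU=\{(y,s)\in B_1\times(-1,0]:\ \min_i\kappa_i[v]<-\eps_1\}.
\]
Corollary \ref{cor:measure} applies to each time slice. By dominated convergence,
\begin{equation}\label{eq:small}
\abs{\cU}\to0 .
\end{equation}
In the coordinates $(y,s)$,
\[
\widehat\cL:=\Lambda^{-k-1}\cL=\partial_s-\hat a^{ij}\partial_i\partial_j+\hat b^i\partial_i,\qquad\abs{\hat a}+\abs{\hat b}\le C .
\]
Indeed, $\abs{a^{ij}}\le C\Lambda^{k-1}$, the Christoffel symbols in the coordinates $x$ are $O(\Lambda)$, and $\partial_tX$ and $SD_\nu\ell$ are bounded. By Lemma \ref{lem:cone} and compactness,
\begin{equation}\label{eq:unif}
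a^{ii}\ge c\Lambda^{k-1}\quad\text{and}\quad\hat a\ge cI\qquad\text{on }\cU .
\end{equation}

\medskip\noindent\emph{Step 3: a subsolution which is positive only on $\cU$.}
Fix a smooth convex function $\phi$ with $0\le\phi'\le1$, $\phi(x)=x$ for $x\ge-\eps_1$, and $\phi(x)>x$ for $x<-\eps_1$. The function $A\mapsto\operatorname{tr}\phi(A)$ is smooth and convex on symmetric matrices. Define
\[
Z=\operatorname{tr}\phi(h/\Lambda)-\Theta
\]
on $B_1\times[-1,0]$. Then $Z\le C_2$ for a constant $C_2$. Outside $\cU$ we have $Z=H/\Lambda-\Theta\le0$ for $\abs y<1$, $s>-1$. By \eqref{eq:bad},
\[
Z(0,0)\ge c_1:=\phi(-2\eps_1)+2\eps_1>0 .
\]
The convexity of $\phi$, \eqref{eq:Lh}, and $G\le C\Lambda^{k+1}$ give
\[
\cL\operatorname{tr}\phi(h/\Lambda)\le\frac1\Lambda\sum_i\phi'(\kappa_i/\Lambda)(\cL h)_{ii}\le C\Lambda^{k+1}+\frac C\Lambda\abs{\nabla S}^2 .
\]
Since $\theta<1$, we have $\partial_S^2\Theta\le-c$. Using \eqref{eq:LS}, \eqref{eq:Lu} and Young's inequality for the mixed term, we get
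\[
\cL\Theta\ge c\abs{\nabla S}_a^2-C(1+G).
\]
On $\cU$ the term $c\abs{\nabla S}_a^2$ absorbs $C\Lambda^{-1}\abs{\nabla S}^2$ for large $\Lambda$, by \eqref{eq:unif}. Hence $\widehat\cL Z\le C$ on $\cU$.

\medskip\noindent\emph{Step 4: the measure estimate.}
We use the parabolic Aleksandrov--Bakelman--Pucci argument, in the form given by Tso \cite{Tso85}. The function $W=Z-C_2(\abs y^2-s)$ is nonpositive on the parabolic boundary of $B_1\times(-1,0]$. It satisfies $W(0,0)\ge c_1$, $\{W>0\}\subset\cU$, and $\widehat\cL W\le C$ on $\cU$. Let
\[
\mathcal C=\{W>0,\ \abs{DW}\le c_1,\ W_s\ge0,\ D^2W\le0\}\subset\cU .
\]
For $\abs p<c_1/4$ and $c_1/2<z<c_1$, consider the first time at which $W$ touches $z+\ip py$. The touching point lies in $\mathcal C$, and the map
\[
(y,s)\longmapsto\big(DW,\ W-\ip y{DW}\big)
\]
sends it to $(p,z)$. The Jacobian of this map is $W_s\det D^2W$. On $\mathcal C$, the inequality $\widehat\cL W\le C$ and \eqref{eq:unif} give $W_s+c\abs{D^2W}\le C$. The area formula therefore yields $c_1^{n+1}\le C\abs{\cU}$, which contradicts \eqref{eq:small}.
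\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Take $\psi(X,\nu)=\ip X\nu/g(X,\nu)$ and $\beta=1$. Then $S=u$ on $M$, and the velocity in \eqref{eq:general} is the tangent field $X^\top$. So $M_t\equiv M$ is a solution on $[0,1]$. It satisfies \eqref{eq:hyp} with $K$ depending only on the stated quantities. The maximum of $H/\Theta$ is attained at every time, in particular at $t_0=1$. Apply Proposition \ref{prop:c2} with $\tau=1$.
\end{proof}

\section{Long-time existence and higher regularity}\label{sec:reg}

We return to the solution of Section \ref{sec:c0c1}.

\begin{proposition}\label{prop:lte}
The solution exists for all time. Its principal curvatures stay in a compact subset of $\Gamma_k$, and $\norm{\vartheta(\cdot,t)}_{C^j(\Sn)}\le C_j$ for all $j$ and $t$.
\end{proposition}

\begin{proof}
Fix $\tau\in(0,T)$. All derivatives are bounded on $[0,\tau]$. Let first $k\ge2$. Lemma \ref{lem:speed} and Proposition \ref{prop:c1} give \eqref{eq:hyp} on $[0,T)$. Applying Proposition \ref{prop:c2} on each $[0,T']$, $T'<T$, we obtain $\abs h\le C$. As $\sigma_k\ge c$, the curvatures stay in a compact subset of $\Gamma_k$.

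For $k\ge2$ the right side of \eqref{eq:scalar} is not concave in the Hessian, so we treat time and space separately, as in \cite{And04}. Equation \eqref{eq:P} is uniformly parabolic with bounded coefficients. By the Krylov--Safonov estimate \cite[Chapter VII]{Lie96}, $P$ is uniformly H\"older continuous. On each time slice,
\[
\sigma_k^{1/k}(I-\gamma\bn^2\vartheta\,\gamma)=\big(Pe^{-m\vartheta}\varrho^{k-1}/f(\nu)\big)^{1/k}.
\]
The operator on the left is concave in the Hessian and uniformly elliptic on the relevant compact range. The coefficients $\gamma$ are Lipschitz and the right side is H\"older continuous. The Evans--Krylov--Caffarelli estimate \cite[Theorems 6.6 and 8.1]{CC95} gives a uniform spatial $C^{2,\mu}$ bound for some $\mu>0$. Since $\abs{\vartheta_t}\le C$, interpolation shows that $\bn\vartheta$ and $\bn^2\vartheta$ are also H\"older continuous in time. Schauder estimates for the differentiated equation now bound all higher derivatives. When $m=0$, the function $\beta(t)$ disappears on differentiating in space.

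If $k=1$, then \eqref{eq:scalar} is quasilinear, and it is uniformly parabolic by Proposition \ref{prop:c1}. The H\"older gradient estimate \cite[Chapter XII]{Lie96} and Schauder theory give the same bounds. When $m=0$ we apply them to $\vartheta-\int_{t_1}^t\beta$ on unit time intervals $[t_1,t_1+1]$.

If $T$ were finite, $M_t$ would converge smoothly to an admissible hypersurface as $t\to T$, and the solution could be continued. So $T=\infty$.
\end{proof}

\section{Exponential convergence to the soliton}\label{sec:conv}

\begin{proposition}\label{prop:conv}
There are constants $\beta_*>0$ and $\omega>0$ such that the solution of \eqref{eq:normflow} with the constant $\beta=\beta_*$ satisfies \eqref{eq:rate}, and its limit is an admissible solution of \eqref{eq:stationary} with this constant. If $m>0$, then $\beta_*$ is the given constant $\beta$ and $\omega=m\beta$.
\end{proposition}

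\begin{proof}
We first show that
\begin{equation}\label{eq:decay}
\abs{P-\beta_*}\le Ce^{-\omega t}.
\end{equation}
For $m>0$ this is Lemma \ref{lem:speed}. For $m=0$, equation \eqref{eq:P} has no zero-order term and is uniformly parabolic with bounded coefficients. Apply the Harnack inequality on $\Sn\times[t,t+1]$ to the nonnegative solutions $P-\min P(\cdot,t)$ and $\max P(\cdot,t)-P$. This gives
\[
\osc P(\cdot,t+1)\le(1-c)\osc P(\cdot,t)
\]
with $c>0$ independent of $t$. So the monotone functions $\min P$ and $\max P$ converge exponentially to a common limit $\beta_*>0$, and \eqref{eq:decay} follows. By \eqref{eq:beta}, also $\abs{\beta(t)-\beta_*}\le Ce^{-\omega t}$. Replacing $\beta(t)$ by $\beta_*$ thus dilates $M_t$ by a factor that converges to a positive limit. It leaves $P$ unchanged and preserves all the estimates above.

In both cases $P-\beta_*$ solves a homogeneous linear uniformly parabolic equation. By Proposition \ref{prop:lte} its coefficients are bounded together with all derivatives. Schauder estimates and \eqref{eq:decay} give $\norm{P-\beta_*}_{C^j}\le C_je^{-\omega t}$. Integrating $\vartheta_t=\beta_*-P$ in time proves \eqref{eq:rate}. The limit is admissible by Proposition \ref{prop:lte}, and it satisfies $P=\beta_*$, which is \eqref{eq:stationary}.
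\end{proof}

\section{Uniqueness and convexity of the stationary solution}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Let $\vartheta_1,\vartheta_2$ be admissible solutions of \eqref{eq:stationary} with constants $\beta_1,\beta_2$. If $m>0$ and $\beta_1=\beta_2$, then $\vartheta_1=\vartheta_2$. If $m=0$, then $\beta_1=\beta_2$ and $\vartheta_1-\vartheta_2$ is constant.
\end{proposition}

\begin{proof}
At a maximum of $\vartheta_1-\vartheta_2$ the gradients agree and $\bn^2\vartheta_1\le\bn^2\vartheta_2$. By \eqref{eq:scalar}, $\beta_1e^{-m\vartheta_1}\ge\beta_2e^{-m\vartheta_2}$ there. Together with the symmetric inequality, this proves the first assertion, and it gives $\beta_1=\beta_2$ when $m=0$. In the latter case, near any maximum point the functions $s\vartheta_1+(1-s)\vartheta_2$, $0\le s\le1$, are admissible, because $\Gamma_k$ is convex. So $\vartheta_1-\vartheta_2$ satisfies there a linear elliptic equation without zero-order term. By the strong maximum principle its maximum set is open, hence equal to $\Sn$.
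\end{proof}

For $m>0$ this also follows from the criterion of Ding and Li \cite[Theorem 6.1]{DL25}. The next lemma is the principal-radius estimate of \cite{SSY26}, which was proved there for $\alpha\ge k+1$ assuming bounds for $r$ and $u$.

\begin{lemma}\label{lem:convex}
If $M_0$ is strictly convex, then $\kappa_i\ge c>0$ on $M_t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
It suffices to bound the principal radii uniformly for as long as $M_t$ is strictly convex. In Gauss-map coordinates they are the eigenvalues of $b=\bn^2u+uI$, and $u_t=-S+\beta u$. Here $S=f(x)r^\alpha\widetilde F(b)^{-k}$, where $\widetilde F=(\sigma_n/\sigma_{n-k})^{1/k}$ is increasing and concave. Suppose that the largest eigenvalue $\lambda=b_{11}$ attains its space-time maximum at a positive time, with $b$ diagonal. There $\bn b_{11}=0$, $\bn^2b_{11}\le0$, and
\begin{equation}\label{eq:radius}
0\le\partial_tb_{11}=-S_{11}-S+\beta\lambda .
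\end{equation}
Put $A=(\log r)_1=\lambda u_1/r^2$ and $B=-k(\log\widetilde F)_1$. From $r^2=u^2+\abs{\bn u}^2$ and the symmetry of $\bn b$,
\[
(\log r)_{11}=\frac{\lambda(\lambda-u)}{r^2}-2A^2 .
\]
Concavity and the commutation formula $b_{pp;11}=b_{11;pp}+b_{pp}-\lambda$ give $\bn_1\bn_1(\widetilde F(b))\le0$. Hence $-k(\log\widetilde F)_{11}\ge B^2/k$. Moreover, since $\alpha\ge k+1$,
\[
\frac{B^2}k+\big((\log f)_1+\alpha A+B\big)^2\ge\frac{((\log f)_1+\alpha A)^2}{k+1}\ge\alpha A^2-C\lambda .
\]
Adding these terms, we find
\[
\frac{S_{11}}S\ge\alpha\Big(\frac{\lambda^2}{r^2}-A^2\Big)-C(1+\lambda)\ge\frac{\alpha u^2}{r^4}\lambda^2-C(1+\lambda).
\]
With \eqref{eq:radius} and Proposition \ref{prop:c1}, this gives $\lambda\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:lte} and \ref{prop:conv} give long-time existence and exponential convergence. By Proposition \ref{prop:unique}, the constant $\beta_*$ does not depend on $M_0$, and the stationary solution is unique in the stated sense. If $M_0$ is a round sphere, the limit is strictly convex by Lemma \ref{lem:convex}. By uniqueness, every admissible stationary solution is strictly convex. Hence every $M_t$ is strictly convex for large $t$, and Lemma \ref{lem:convex} shows that strict convexity, once reached, is preserved.
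\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $\alpha=k+1$ and $f=\phi$. By \eqref{eq:density}, the density of $C_{k,n-k}(K,\cdot)$ is $c\phi$ exactly when $\partial K$ solves \eqref{eq:stationary} with $\beta=1/((n+1)c)$. Apply case (b) of Theorem \ref{thm:main}.
\end{proof}

\section{Sharpness of the range}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) Since $\alpha-k<1$, we can choose $\mu\in(1,2)$ and $\theta\in(0,1)$ with $\alpha-k(2-\mu)\le\theta$. For $0<a\le1$ and $x\in\R^n$, $\abs x\le1$, put
\[
\rho=(\abs x^2+a^2)^{1/2},\qquad w(x,a)=\rho^\mu-a^\mu-a .
\]
Then $\abs{Dw}\le3$, $\abs{\partial_aw}\le C$ and $D^2w\ge\mu(\mu-1)\rho^{\mu-2}I$. Since $w(0,a)=-a$, we have $C^{-1}\rho\le r\le C\rho$ on the graph of $w(\cdot,a)$. Therefore, on this graph,
\[
f(\nu)r^\alpha\sigma_k\ge c\rho^{\alpha-k(2-\mu)}\ge ca^\theta .
\]
Let $a'=-c_0a^\theta$ and $a(0)=a_0$, with $c_0>0$ small and independent of $a_0$. Then the graphs move upward strictly more slowly than \eqref{eq:flow} prescribes. The function $a$ vanishes at the time $T_0=a_0^{1-\theta}/(c_0(1-\theta))$.

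Let $B$ be the closed ball of radius $1/10$ centered at $(0,1/2)\in\R^n\times\R$. The open convex set $\{x_{n+1}>3\abs x-a_0\}\cap B_1(0)$ contains $B$ and the origin, and it lies above the graph of $w(\cdot,a_0)$. Choose a smooth strictly convex $M_0$ in this set which encloses $B$ and the origin. Let $[0,T)$ be the maximal interval of the admissible solution of \eqref{eq:flow}. The solution moves inward, so it stays in $B_1(0)$. By comparison at a first touching point, it stays above the graph of $w(\cdot,a(t))$. Since $w(0,a(t))\to0$ as $t\to T_0$, we must have $T\le T_0$.

On the other hand, the speed in \eqref{eq:flow} is bounded on the spheres concentric with $B$ with radii in $[1/20,1/10]$. By comparison, $M_t$ encloses the concentric ball of radius $1/20$ for $t<\min\{T,T_1\}$, where $T_1>0$ does not depend on $a_0$. It remains to take $a_0$ so small that $T_0<T_1$.

(ii) An admissible solution is strictly convex. The measures of normal and of radial directions are $dx=\sigma_n\,dA$ and $d\xi=ur^{-n-1}dA$. So \eqref{eq:stationary} says that $f(x)\,dx=\beta\,d\xi$, and in particular $\int_{\Sn}f=\beta\abs{\Sn}$. Let $\Omega$ be as in \eqref{eq:aleks}. Since $u>0$, the radial directions of the points with normal in $\Omega$ form a compact subset of $\Sn\setminus\Omega^*$. The latter is a nonempty proper open subset of $\Sn$. Hence $\int_\Omega f<\beta(\abs{\Sn}-\abs{\Omega^*})$, which is \eqref{eq:aleks}.
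\end{proof}

\end{document}
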